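\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Def*}{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Rad}{Rad}

\title[Maximal amenable subrelations of arithmetic groups]{Maximal amenable subrelations and measurable bounded generation of arithmetic groups}
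\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every free ergodic probability measure preserving action of a lattice in a semisimple group of rank at least two admits transformations $T$ and $U$ such that $(m,n)\mapsto T^mU^nx$ is a bijection from $\Z^2$ onto the orbit of almost every point $x$. Each of them gives a hyperfinite subfactor which is a maximal von Neumann subalgebra of the crossed product. In rank one, no finite product of amenable subrelations exhausts the orbits. This determines which $S$-arithmetic groups are measurably boundedly generated.
\end{abstract}

\maketitle

\section{Introduction}

This article is about how large the amenable parts of an arithmetic group $\Gamma$ can be. Alekseev and Carderi \cite{AC} classified the maximal amenable subgroups $\Lambda<\Gamma$ up to commensurability and proved that they are singular. By the criterion of Boutonnet and Carderi \cite{BC}, for every free probability measure preserving action $\Gamma\curvearrowright X$ the algebra $L^\infty(X)\rtimes\Lambda$ is then maximal amenable in $L^\infty(X)\rtimes \Gamma$. Equivalently, the $\Lambda$-orbits form a maximal amenable subrelation of the orbit equivalence relation of $\Gamma$.

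When all primes are inverted, amenable subgroups can be very large. The Borel subgroup of $\mathbf{PGL}_2(\Q)$ has just two double cosets, and the torus $\Q(i)^\times/\Q^\times$ is a complement to it. In finitely generated arithmetic groups they are much smaller: every amenable subgroup of $\mathbf{SL}_3(\Z)$ lies in a proper congruence subgroup. Products of amenable subgroups are a subtle matter as well. The group $\mathbf{SL}_3(\Z)$ is boundedly generated, that is, it is a product of finitely many cyclic subgroups \cite{CK}, and for a long time the same was expected of all higher rank lattices. Corvaja, Rapinchuk, Ren and Zannier \cite{CRRZ} showed that this fails for the anisotropic ones. Two cyclic subgroups are never enough, since a product of two abelian groups is metabelian \cite{Ito}.

Our first result says that, once subgroups are replaced by subrelations, bounded generation is governed by the rank alone. Moreover, two cyclic factors suffice, and the factorization can be made unique. An \emph{action} will always be essentially free, ergodic and probability measure preserving.

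\begin{ThmA}[Theorem \ref{thm:lattices}]\label{A}
Let $G=\prod_{i=1}^s\mathbf G_i(k_i)$, where each $\mathbf G_i$ is a connected semisimple group over a local field $k_i$, and assume that $r=\sum_i\rk_{k_i}\mathbf G_i\geqslant1$. Let $\Gamma<G$ be a lattice and let $\cR$ be the orbit equivalence relation of an action $\Gamma\curvearrowright(X,\mu)$. The following conditions are equivalent:
\begin{enumerate}
\item $r\geqslant 2$;
\item $\cR$ is a product $\cR_1\cdots\cR_k$ of finitely many amenable subrelations;
\item there are ergodic measure preserving transformations $T,U$ of $X$ such that for almost every $x$ the map $(m,n)\mapsto T^mU^nx$ is a bijection from $\Z^2$ onto $\Gamma x$.
\end{enumerate}
\end{ThmA}

The two factors can be chosen so that both of them behave like the Borel subgroup of $\mathbf{PGL}_2(\Q)$.

\begin{Def*}
A subrelation $\cS\subseteq\cR$ is doubly transitive if $\cS E\cS=\cR\setminus\cS$ for every non-null subset $E\subseteq\cR\setminus\cS$.
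\end{Def*}

\begin{ThmA}[Theorem \ref{thm:main}, Corollary \ref{cor:vN}]\label{B}
If $r\geqslant2$, then $T$ and $U$ can be chosen so that both of their orbit equivalence relations are doubly transitive in $\cR$. The hyperfinite factors $L^\infty(X)\rtimes_T\Z$ and $L^\infty(X)\rtimes_U\Z$ are then maximal among all proper von Neumann subalgebras of $L^\infty(X)\rtimes\Gamma$. In particular, they are maximal amenable.
\end{ThmA}

These subrelations also satisfy the measurable form of singularity (Proposition \ref{prop:singular}). For the arithmetic groups considered in \cite{AC}, which need not be semisimple or finitely generated, we obtain a complete answer. Here $K(S)$ denotes the ring of $S$-integers and $\Rad$ the solvable radical.

\begin{ThmA}[Theorem \ref{thm:arithmetic}]\label{C}
Let $\mathbf G$ be a connected linear algebraic group over a number field $K$, let $S$ be a set of places containing the Archimedean ones, and assume that $\Gamma=\mathbf G(K(S))$ is infinite. If $\Rad(\mathbf G)(K(S))$ is finite and $\sum_{v\in S}\rk_{K_v}(\mathbf G/\Rad(\mathbf G))=1$, then no action of $\Gamma$ satisfies condition (ii) of Theorem \ref{A}. In all other cases every action of $\Gamma$ satisfies condition (iii), with both factors doubly transitive.
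\end{ThmA}

Maximal amenable subrelations have mostly been studied in negative curvature. Bowen \cite{Bo} proved that for hyperbolic groups every aperiodic amenable subrelation lies in a unique maximal one, and that this fails for $\mathbf{SL}_3(\Z)$; see \cite{TT} for treeable relations. In higher rank, the closest earlier work is that of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW}. They showed that any two cells of the ideal Poisson--Voronoi tessellation share an unbounded wall, and deduced fixed price one. Their method was extended to products in \cite{BB,Kh}, and Slutsky \cite{Sl} gave a criterion for fixed price one in terms of finite sets $F$ for which $|F\Sigma F^{-1}|$ is much smaller than $|F|^2$. We start from a variant of this criterion, and the idea of grouping points around sparse random centres comes from these papers. The conclusion of Theorem \ref{B} implies cost one (Remark \ref{rem:cost}). Cost one, in contrast, does not imply any factorization: fibred hyperbolic $3$-manifold groups have actions of cost one, and Theorem \ref{A} applies to them with $r=1$.

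Decompositions of $\mathrm{II}_1$ factors into two hyperfinite pieces go back to Ge and Popa \cite{GP}. Popa \cite{Po} proposed to build them by an iterative procedure, and Das and Peterson \cite{DP} brought double ergodicity into this circle of questions. Maximal subalgebras coming from highly transitive group actions were studied by Jiang \cite{Ji}.

We construct the two factors as limits of finite subrelations. The difficulty is that their classes have to meet more and more often, but never in two points. We overcome it by enlarging the two subrelations on disjoint parts of $X$. This forces all pairs of points which have not yet been reached into very few pairs of classes, and each such pair of classes can then be made to meet by moving a single point. The obstruction in rank one is a dimension count for quasi-cocycles, which applies to all acylindrically hyperbolic groups. All our operator algebraic statements concern crossed products; we make no claim about $L\Gamma$ itself.

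\section{Preface and notations}

Throughout, $\Gamma$ is a countably infinite group, $\Gamma\curvearrowright(X,\mu)$ is an action on a standard probability space, $\cR$ is its orbit equivalence relation and $\Delta\subset\cR$ is the diagonal. All sets and maps are Borel, and null sets are ignored. We equip $\cR$ with the measure
\[
\int f\,dm=\int_X\sum_{g\in\Gamma}f(x,gx)\,d\mu(x).
\]
It is invariant under $\Gamma\times\Gamma$, and hence under every injective map which sends each pair to a pair from the same orbit. We refer to this fact as \emph{mass transport}. We will use the following terminology:
\begin{itemize}
\item for $E,E'\subseteq \cR$, the product $EE'$ consists of all $(x,z)$ such that $(x,y)\in E$ and $(y,z)\in E'$ for some $y$;
\item for $\Sigma\subseteq\Gamma$ we put $E_\Sigma=\{(x,gx):x\in X,\ g\in\Sigma\}$, so that $m(E_\Sigma)=|\Sigma|$, and we write $E_g$ for $E_{\{g\}}$;
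\item a subset of $\cR$ is \emph{bounded} if it lies in $E_\Sigma$ for some finite $\Sigma$;
\item a \emph{test function} is a bounded real function on $\cR$ which vanishes outside a bounded set;
\item a \emph{subrelation} is an equivalence relation on $X$ contained in $\cR$, and it is \emph{finite} if its classes are;
\item two subrelations are \emph{transverse} if their intersection is $\Delta$.
\end{itemize}
A subrelation is amenable if and only if it is an increasing union of finite ones, if and only if it is generated by a single transformation \cite{CFW,Dye}. A finite subrelation is an increasing union of bounded ones. It admits a \emph{selector}, that is, a map $X\to X$ which sends all points of a class to one and the same point of this class.

Let $\cS_0,\cS_1$ be finite subrelations. A \emph{rectangle} is a set $C_0\times C_1\subset\cR$, where $C_i$ is a class of $\cS_i$. For $E\subseteq\cR$, we mark every rectangle which meets $E$ by a pair of points of the same orbit, using different pairs for different rectangles, and we let
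\[
\kappa(E;\cS_0,\cS_1)
\]
be the measure of the set of marks. By mass transport it does not depend on the marking, and it is at most $m(E)$. For $f\in L^1(\cR)$ we denote by $\Av_{\cS_0,\cS_1}f$ the function obtained by averaging $f$ over each rectangle, and we put
\[
\|f\|_{\cS_0,\cS_1}=\|\Av_{\cS_0,\cS_1}f\|_1 .
\]
This is the integral, over a set of marks, of the absolute value of the sum of $f$ over the marked rectangle. Both quantities are subadditive in the first argument, and neither increases when $\cS_0$ and $\cS_1$ are enlarged.

The following standard device, which underlies \cite{AW}, allows us to use random constructions in an arbitrary action.

\begin{Lemma}\label{lem:random}
Let $\Omega$ be a standard probability space, let $\Theta\subset\Gamma$ be finite and let $\phi_1,\dots,\phi_s$ be bounded functions on $X\times\Omega^\Theta$. For every $\eps>0$ there is a labelling $\omega\colon X\to\Omega$ such that for all $i$
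\[
\left|\int_X\phi_i\big(x,(\omega(gx))_{g\in\Theta}\big)\,d\mu(x)-\int_X\E\,\phi_i(x,\cdot)\,d\mu(x)\right|<\eps,
\]
where $\E$ is the expectation with respect to independent labels.
\end{Lemma}
\begin{proof}
Borel graphs of bounded degree have finite Borel colourings \cite{KST}. So there is a finite partition of $X$ such that, for every $x$, the points of $\Theta x$ lie in different pieces. As $\mu$ has no atoms, we can assume that all pieces have measure at most $\delta$. Give the pieces independent random labels. The expectation of the first integral is then equal to the second one. Its integrands at $x$ and at $y$ are independent unless $\Theta x$ and $\Theta y$ meet a common piece, which happens on a set of $\mu\otimes\mu$-measure at most $|\Theta|^2\delta$. Thus its variance tends to zero with $\delta$, and Chebyshev's inequality finishes the proof.
\end{proof}

For a probability measure $\theta$ on $\Gamma$ we put
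\[
P_\theta f(x,y)=\sum_{g,h\in\Gamma}\theta(g)\theta(h)f(g^{-1}x,h^{-1}y).
\]
The next lemma is a form of Kaimanovich's double ergodicity theorem \cite{Ka}. We include a proof.

\begin{Lemma}\label{lem:double}
For every real $f\in L^1(\cR)$ and every $\eps>0$ there is a finitely supported $\theta$ such that $\|P_\theta f\|_1<|\int f\,dm|+\eps$.
\end{Lemma}
\begin{proof}
Fix a symmetric probability measure $\sigma$ of full support with $\sigma(1)\geqslant1/2$. Let $A$ and $B$ be the operators of $\sigma$-averaging in the first and in the second variable. They commute. Each of them is the midpoint of the identity and a contraction, so $\|A^n(1-A)\|$ and $\|B^n(1-B)\|$ tend to zero. Let $\phi\in L^\infty(\cR)$ be a weak$^*$ cluster point of $A^nB^n\operatorname{sign}(A^nB^nf)$. Then
\[
|\phi|\leqslant1,\qquad A\phi=B\phi=\phi,\qquad \int\phi f\,dm=\lim_n\|A^nB^nf\|_1 .
\]
It suffices to show that $\phi$ is constant, because we can then take for $\theta$ a finitely supported approximation of $\sigma^{*n}$ with $n$ large.

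Put $\psi=A(\phi^2)-\phi^2$, so that $\psi(x,y)=\sum_g\sigma(g)(\phi(gx,y)-\phi(x,y))^2$. The differences in this sum are fixed by $B$, hence $B\psi\geqslant\psi\geqslant0$. Since $\sigma$ is symmetric,
\[
\int_\Delta B^n\psi\,dm=\int_\Delta A^n\psi\,dm=\int_\Delta A^{n+1}(\phi^2)\,dm-\int_\Delta A^n(\phi^2)\,dm .
\]
This sequence is non-negative, non-decreasing and summable, so it vanishes. As $\sigma$ has full support, the case $n=1$ gives $\psi=0$. Thus $\phi$ is $\Gamma$-invariant in the first variable, and by symmetry also in the second. By ergodicity it is constant.
\end{proof}

\section{Groups with small products}

We only need one property of the acting group. It is a two-set version of the condition in \cite{Sl}; allowing two different sets makes non-uniform lattices as easy to handle as uniform ones.

\begin{Def}
We say that $\Gamma$ has \textbf{small products} if for every finite $\Sigma\subset\Gamma$ and every $\eps>0$ there are finite sets $F_0,F_1\subset\Gamma$ with
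\[
|F_1\Sigma F_0^{-1}|<\eps\,|F_0|\,|F_1| .
\]
\end{Def}

\begin{Prop}\label{prop:lattice}
Let $G$ be as in Theorem \ref{A}, with $r\geqslant2$. Then every lattice $\Gamma<G$ has small products.
\end{Prop}
\begin{proof}
We regard complex factors as real groups. In each factor choose a maximal split torus and a system of positive roots, and let $\mathfrak u_i$ be the sum of the positive root spaces. The product of the tori contains a cocompact lattice $\Lambda\cong\Z^r$. Let $\Lambda^+\subset\Lambda$ be the set of elements on which all positive roots have absolute value at least one, and put $2\rho(a)=\sum_i\log|\det\Ad(a_i)|_{\mathfrak u_i}|$. Thus $\Lambda^+$ is the set of lattice points of a closed cone with non-empty interior in $\mathbb R^r$, and $\rho$ is a linear form which is positive on this cone away from the origin.

We use the Cartan decomposition and the corresponding formula for the Haar measure (\cite[Theorem I.5.8]{He}, \cite[\S I.1]{Wa}) in the following form. There is a compact set $C\subset G$ such that the sets $CaC$, $a\in\Lambda^+$, cover $G$ with bounded multiplicity, and $\vol(CaC)\asymp e^{2\rho(a)}$.

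Let $d_i=\dim\mathfrak u_i$ and put
\[
\ell(g)=\sum_i\log\big\|\textstyle\bigwedge^{d_i}\Ad(g_i)\big\|,
\]
where the operator norms come from the maximum norms in bases of weight vectors. The function $\ell$ is continuous and subadditive, and $\ell(a)=\ell(a^{-1})=2\rho(a)$ for $a\in\Lambda^+$. Hence for $g\in CaC$ both $\ell(g)$ and $\ell(g^{-1})$ differ from $2\rho(a)$ by a bounded amount. The sets $B_t=\{\ell\leqslant t\}$ therefore satisfy, for large $t$,
\[
\vol(B_t)\asymp\sum_{a\in\Lambda^+,\ 2\rho(a)\leqslant t}e^{2\rho(a)}\asymp t^{r-1}e^t,\qquad B_t\Sigma B_t^{-1}\subseteq B_{2t+c},
\]
where $c$ does not depend on $t$. Since $r\geqslant2$, we can choose $t$ with $\vol(B_{2t+c})<\eps\vol(B_t)^2$. Here the Haar measure is normalized so that a fundamental domain $\mathcal D$ for $G/\Gamma$ has volume one.

For $s\in\mathcal D$ put $F(s)=\{g\in\Gamma:sg\in B_t\}$. The integral of $|F(s_0)||F(s_1)|$ over $\mathcal D\times\mathcal D$ is $\vol(B_t)^2$. On the other hand,
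\[
|F(s_1)\Sigma F(s_0)^{-1}|\leqslant|s_1\Gamma\cap B_{2t+c}\,s_0|,
\]
and the right hand side has integral $\vol(B_{2t+c})$. So some pair $F(s_0),F(s_1)$ is as required.
\end{proof}

\begin{Lemma}\label{lem:permanence}
The group $\Gamma$ has small products in each of the following cases:
\begin{enumerate}
\item it is an increasing union of groups with small products;
\item its quotient by a finite normal subgroup has small products;
\item it has an infinite amenable normal subgroup.
\end{enumerate}
\end{Lemma}
\begin{proof}
Item (i) is clear. In (ii), lift $F_0$ and $F_1$ bijectively; the product set grows at most by the order of the kernel. In (iii), choose a subset $F_0$ of the normal subgroup with $|F_0|>2|\Sigma|/\eps$. Then choose a F\o lner set $F_1$ in it with $|F_1gF_0^{-1}g^{-1}|\leqslant2|F_1|$ for all $g\in\Sigma$. We get $|F_1\Sigma F_0^{-1}|\leqslant 2|\Sigma||F_1|$.
\end{proof}

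\section{Merging finite subrelations}

In this section and the next one, $\Gamma$ has small products. We first show that any bounded set can be packed into very few rectangles, and that one can make a given function cancel inside these rectangles as much as its integral permits.

\begin{Lemma}\label{lem:cells}
Let $\Sigma\subset\Gamma$ be a finite symmetric set containing $1$, let $f$ be a test function vanishing outside $E_\Sigma$, and let $\eps>0$. There are bounded subrelations $\cC_0,\cC_1$ such that
\[
\cC_i\cap E_\Sigma=\Delta,\qquad\kappa(E_\Sigma;\cC_0,\cC_1)<\eps,\qquad\|f\|_{\cC_0,\cC_1}<\Big|\int f\,dm\Big|+\eps .
\]
\end{Lemma}
\begin{proof}
We may assume that $|f|\leqslant1$. By Lemma \ref{lem:double} there is $\theta$ with finite support $D$ such that $\|P_\theta f\|_1<|\int f\,dm|+\eps/2$. Fix a large number $L>1$ and a small number $\eta\in(0,1)$. Since $\Gamma$ has small products, there are $F_0,F_1$ such that
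\[
\delta_0\delta_1|H|<\eta,\qquad\text{where}\quad H=F_1D\Sigma D^{-1}F_0^{-1},\quad\delta_i=L/|F_i| .
\]
As $|H|\geqslant\max(|F_0|,|F_1|)$, we have $\delta_i<1$. Let $\nu_i$ be the convolution of the uniform probability measure on $F_i$ with $\theta$, so that $\nu_i(g)\leqslant1/|F_i|$ for all $g$. Put
\[
\Phi f(z,z')=\sum_{g,h}\nu_0(g)\nu_1(h)f(g^{-1}z,h^{-1}z').
\]
This function vanishes outside $E_H$. It is an average of translates of $P_\theta f$, so $\|\Phi f\|_1\leqslant\|P_\theta f\|_1$.

We now perform a random construction, independently for $i=0$ and $i=1$. Let $Z_i$ contain every point independently with probability $\delta_i$, and put
\[
w_i(x,gx)=\frac{\nu_i(g)}{\delta_i}1_{Z_i}(gx),\qquad W_i(x)=\sum_zw_i(x,z),\qquad \bar w_i(x,z)=\frac{w_i(x,z)}{\max(1,W_i(x))}.
\]
Given $Z_i$, every point $x$ independently chooses $p_i(x)=z$ with probability $\bar w_i(x,z)$; with the remaining probability $p_i(x)$ is undefined. We have $w_i\leqslant1/L$, and $W_i(x)$ has mean one and variance at most $1/L$. Hence $p_i(x)$ is undefined with probability at most $L^{-1/2}$, and two given distinct points make the same choice with probability at most $1/L$. Let $B_i$ be the set of those $x$ for which $p_i(x)$ is undefined or equal to $p_i(gx)$ for some $g\in\Sigma\setminus\{1\}$. Then
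\begin{equation}\label{eq:small}
\E\,\mu(B_i)\leqslant L^{-1/2}+|\Sigma|/L,\qquad\E\, m\big(E_H\cap(Z_0\times Z_1)\big)=\delta_0\delta_1|H|<\eta .
\end{equation}
Here and below, the expectation of an integral means the integral of the pointwise expectations for independent labels. Consider the push-forward
\[
f'(z,z')=\sum_{p_0(x)=z,\ p_1(y)=z'}f(x,y).
\]

\begin{Claim}
We have $\E\|f'\|_1\leqslant\|P_\theta f\|_1+2|\Sigma|L^{-1/2}+|\Sigma|\sqrt{2\eta}$.
\end{Claim}
\begin{proof}[Proof of Claim]
The conditional expectation of $f'$ given $Z_0$ and $Z_1$ is
\[
f_1(z,z')=\sum_{x,y}f(x,y)\bar w_0(x,z)\bar w_1(y,z').
\]
Replacing $\bar w_i$ by $w_i$ in this formula gives $f_2=(\delta_0\delta_1)^{-1}1_{Z_0\times Z_1}\Phi f$, and $\E\|f_2\|_1=\|\Phi f\|_1$. We have $\bar w_i\leqslant w_i$ and $\E\sum_z\bar w_i(x,z)\geqslant1-L^{-1/2}$, so mass transport yields
\[
\E\|f_2-f_1\|_1\leqslant\big(1-(1-L^{-1/2})^2\big)\|f\|_1\leqslant2|\Sigma|L^{-1/2}.
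\]
Given $Z_0$ and $Z_1$, the number $f'(z,z')$ is a sum of random variables indexed by the pairs $(x,y)\in E_\Sigma$. Two of them are independent unless the pairs have the same first or the same second coordinate, so each is correlated with at most $2|\Sigma|$ of them. The conditional variance is therefore at most
\[
2|\Sigma|\sum_{x,y}|f(x,y)|w_0(x,z)w_1(y,z')=\frac{2|\Sigma|}{\delta_0\delta_1}1_{Z_0\times Z_1}(z,z')\,\Phi|f|(z,z').
\]
It follows that $\E|f'-f_1|\leqslant(2|\Sigma|\delta_0\delta_1\Phi|f|)^{1/2}$ pointwise. The function $\Phi|f|$ vanishes outside $E_H$ and has integral at most $|\Sigma|$. By the Cauchy--Schwarz inequality, $\E\|f'-f_1\|_1\leqslant|\Sigma|(2\delta_0\delta_1|H|)^{1/2}$.
\end{proof}

The quantities in \eqref{eq:small} and in the Claim are integrals over $X$ of bounded functions of finitely many labels. By Lemma \ref{lem:random}, there are Borel sets $Z_i$ and maps $p_i$ for which all these bounds hold without expectations, up to an arbitrarily small error.

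Let the classes of $\cC_i$ be the fibres of the restriction of $p_i$ to $X\setminus B_i$, together with the single points of $B_i$. This subrelation is bounded, and $\cC_i\cap E_\Sigma=\Delta$. Let $E'$ be the set of $(x,y)\in E_\Sigma$ with $x\in B_0$ or $y\in B_1$, so that $m(E')\leqslant|\Sigma|(\mu(B_0)+\mu(B_1))$. Marking the rectangle of a pair $(x,y)\in E_\Sigma\setminus E'$ by $(p_0(x),p_1(y))$, we obtain
\[
\kappa(E_\Sigma;\cC_0,\cC_1)\leqslant m\big(E_H\cap(Z_0\times Z_1)\big)+m(E'),\qquad\|f\|_{\cC_0,\cC_1}\leqslant\|f'\|_1+2m(E').
\]
This gives the result if $L$ is large enough and $\eta$ is small enough.
\end{proof}

We will apply this to classes rather than to points.

\begin{Prop}\label{prop:merge}
Let $\cS_0,\cS_1$ be bounded subrelations and let $A_i\subseteq X$ be $\cS_i$-invariant. Let $E,N\subset\cR$ be bounded sets with $E\subseteq A_0\times A_1$, let $f$ be a test function vanishing outside $E$, and let $\eps>0$. Then there are bounded subrelations $\cS_i'\supseteq\cS_i$ such that
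\begin{enumerate}
\item $\cS_i'\setminus\cS_i$ is contained in $A_i\times A_i$ and is disjoint from $N$;
\item $\kappa(E;\cS_0',\cS_1')<\eps$;
\item $\|f\|_{\cS_0',\cS_1'}<|\int f\,dm|+\eps$.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $r_i$ be a selector for $\cS_i$, and let $\tilde f$ be the push-forward of $f$ under $r_0\times r_1$. It is a test function with the same integral as $f$. Choose a finite symmetric $\Sigma\ni1$ such that $E_\Sigma$ contains $(r_0\times r_1)(E)$ and both sets $(r_i\times r_i)(N)$. Apply Lemma \ref{lem:cells} to $\Sigma$ and $\tilde f$, and put
\[
\cS_i'=\cS_i\cup\{(x,y)\in A_i\times A_i:(r_i(x),r_i(y))\in\cC_i\}.
\]
Item (i) follows from $\cC_i\cap E_\Sigma=\Delta$. The map $r_0\times r_1$ sends different $(\cS_0',\cS_1')$-rectangles in $A_0\times A_1$ into different $(\cC_0,\cC_1)$-rectangles. The sum of $f$ over one of the former is the sum of $\tilde f$ over the corresponding one of the latter. This gives (ii) and (iii).
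\end{proof}

\section{Doubly transitive factorizations}

The construction alternates between two steps. The first one enlarges the product of a transverse pair while keeping the pair transverse. For a subrelation $\cS$ and a set $B\subseteq X$, we write $\cS\ominus B$ for the subrelation obtained from $\cS$ by turning every point of $B$ into a class of its own.

\begin{Prop}\label{prop:product}
Let $\cS_0,\cS_1$ be transverse bounded subrelations, let $g\in\Gamma$ and let $\eps>0$. There are transverse bounded subrelations $\cS_0',\cS_1'$ and a set $B$ with $\mu(B)<\eps$ such that
\[
\cS_0'\supseteq\cS_0,\qquad\cS_1'\supseteq\cS_1\ominus B,\qquad m(E_g\setminus\cS_0'\cS_1')<\eps .
\]
\end{Prop}
\begin{proof}
Let $n$ be a bound for the size of the classes of $\cS_1$, and put $\delta=\eps/4n$.

\begin{Claim}
There are transverse bounded subrelations $\cT_0\supseteq\cS_0$ and $\cT_1\supseteq\cS_1$ such that the set $D=E_g\setminus\cT_0\cS_1$ satisfies $\kappa(D;\cT_0,\cT_1)<2\delta$.
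\end{Claim}
\begin{proof}[Proof of Claim]
Call $(\cT_0,\cT_1,V)$ admissible if $\cT_i\supseteq\cS_i$ are transverse bounded subrelations, $V$ is a $\cT_1$-invariant set on which $\cT_1$ coincides with $\cS_1$, and
\[
\kappa\big(D\setminus(X\times V);\cT_0,\cT_1\big)<\delta,\qquad\text{where }D=E_g\setminus\cT_0\cS_1 .
\]
The triple $(\cS_0,\cS_1,X)$ is admissible. We will show that every admissible triple gives another one in which $\mu(V)$ is multiplied by at most $1-4^{-n}/2$. After finitely many steps we reach $\mu(V)<\delta$, and the Claim follows because $m(D\cap(X\times V))\leqslant\mu(V)$.

Let $A_0$ be the union of a random family of $\cT_0$-classes, each of them included independently with probability $1/2$. Call an $\cS_1$-class $C\subseteq V$ active if
\begin{itemize}
\item no $\cT_0$-class which meets $C$ is contained in $A_0$;
\item every $\cT_0$-class which meets $g^{-1}C$ but not $C$ is contained in $A_0$.
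\end{itemize}
These conditions concern two disjoint families of at most $n$ classes each. So $C$ is active with probability at least $4^{-n}$, however large the classes of $\cT_0$ are. By Lemma \ref{lem:random}, we can fix $A_0$ so that the union $A_1$ of the active classes has measure at least $4^{-n}\mu(V)/2$. The two conditions say that
\[
A_0\cap A_1=\emptyset\qquad\text{and}\qquad E:=D\cap(X\times A_1)\subseteq A_0\times A_1 .
\]
Apply Proposition \ref{prop:merge} to $\cT_0,\cT_1$, with $N=\cT_0\cup\cT_1$ and $f=0$. We get $\cT_0',\cT_1'$ for which $\kappa(E;\cT_0',\cT_1')$ is as small as we wish.

The new subrelations are transverse. Indeed, a pair in $\cT_i'\setminus\cT_i$ does not belong to $\cT_{1-i}$, because it is not in $N$. It does not belong to $\cT'_{1-i}\setminus\cT_{1-i}$ either, because $A_0$ and $A_1$ are disjoint. Finally, $E_g\setminus\cT_0'\cS_1\subseteq D$, so the triple $(\cT_0',\cT_1',V\setminus A_1)$ is admissible once $\kappa(E;\cT_0',\cT_1')$ is small enough.
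\end{proof}

In every $(\cT_0,\cT_1)$-rectangle which meets $D$, choose one pair $(x,gx)\in D$. Let $W$ be the set of first coordinates of the chosen pairs. Let $Y$ be the set of all $y$ such that the rectangle of $(y,y)$ meets $D$. We have $\mu(W)=\kappa(D;\cT_0,\cT_1)<2\delta$. By transversality a rectangle contains at most one diagonal pair, so $\mu(Y)<2\delta$ as well. Let $B$ be the $\cS_1$-saturation of $W\cup Y$; then $\mu(B)<4n\delta=\eps$.

Put $\cS_0'=\cT_0$. Replace every $\cT_1$-class $C$ by
\[
C'=\big(C\setminus(W\cup Y)\big)\cup\{x\in W:gx\in C\}.
\]
The non-empty sets $C'$ and the single points of $Y\setminus W$ are the classes of a bounded subrelation $\cS_1'\supseteq\cS_1\ominus B$. Let $C_0$ be a $\cT_0$-class. If $C_0\times C$ meets $D$, then $C_0\cap C\subseteq Y$, and $C_0\cap C'$ consists of exactly one point, the first coordinate of the chosen pair. Otherwise $C_0\cap C'\subseteq C_0\cap C$. Thus $\cS_0'$ and $\cS_1'$ are transverse.

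It remains to check that $(x,gx)\in\cS_0'\cS_1'$ whenever $gx\notin B$. Let $C_0\times C$ be the $(\cT_0,\cT_1)$-rectangle of $(x,gx)$. The whole $\cS_1$-class of $gx$ lies in $C'$. If $(x,gx)\notin D$, then $C_0$ meets this class. If $(x,gx)\in D$, we have just seen that $C_0$ meets $C'$.
\end{proof}

The second step works towards double transitivity. For a bounded subrelation $\cS$ and a test function $f$, put
\[
d(f,\cS)=2\min\Big(\int h^+dm,\int h^-dm\Big)=\|h\|_1-\Big|\int h\,dm\Big|,\qquad\text{where } h=1_{\cR\setminus\cS}\Av_{\cS,\cS}f .
\]

\begin{Prop}\label{prop:transitive}
Let $\cS,\cT$ be transverse bounded subrelations, let $f$ be a test function and let $\eps>0$. There is a bounded subrelation $\cS'\supseteq\cS$, transverse to $\cT$, with $d(f,\cS')<\eps$.
\end{Prop}
\begin{proof}
By iteration, it suffices to achieve $d(f,\cS')\leqslant\frac45d(f,\cS)$, and we may assume that $d(f,\cS)>0$. Let $h$ be as above and fix $\delta>0$. Assign every $\cS$-class independently to $A_0$ or to $A_1$, with equal probabilities. A pair outside $\cS$ lies in $A_0\times A_1$ with probability $1/4$. By Lemma \ref{lem:random}, there is an $\cS$-invariant partition $X=A_0\sqcup A_1$ for which the integrals of $h^+$ and $h^-$ over $A_0\times A_1$ are arbitrarily close to a quarter of their total integrals. So we can arrange that $h_0=h1_{A_0\times A_1}$ satisfies
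\[
\|h_0\|_1-\Big|\int h_0\,dm\Big|>\tfrac14d(f,\cS)-\delta .
\]
Apply Proposition \ref{prop:merge} to $\cS_0=\cS_1=\cS$, the function $h_0$ and $N=\cT$, with error $\delta$. Since $A_0$ and $A_1$ are disjoint, $\cS'=\cS_0'\cup\cS_1'$ is a bounded subrelation. It is transverse to $\cT$, and $\|h_0\|_{\cS',\cS'}<|\int h_0\,dm|+\delta$. Outside $\cS'$ we have $\Av_{\cS',\cS'}f=\Av_{\cS',\cS'}h$. Therefore
\begin{align*}
d(f,\cS')&\leqslant\|h\|_{\cS',\cS'}-\Big|\int h\,dm\Big|\\
&\leqslant\|h\|_1-\|h_0\|_1+\Big|\int h_0\,dm\Big|+\delta-\Big|\int h\,dm\Big|<\tfrac34d(f,\cS)+2\delta .
\end{align*}
Choosing $\delta$ small finishes the proof.
\end{proof}

\begin{Thm}\label{thm:main}
Let $\Gamma$ be a group with small products, for instance a lattice as in Proposition \ref{prop:lattice}, and let $\Gamma\curvearrowright(X,\mu)$ be an action. There are ergodic measure preserving transformations $T,U$ of $X$ such that $(m,n)\mapsto T^mU^nx$ is a bijection from $\Z^2$ onto $\Gamma x$ for almost every $x$, and such that the orbit equivalence relations of $T$ and of $U$ are doubly transitive in $\cR$.
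\end{Thm}
\begin{proof}
Fix a countable set $\mathcal F$ of test functions which is dense in the real space $L^1(\cR)$. A task is either an element $g\in\Gamma$ or a pair $(f,i)\in\mathcal F\times\{0,1\}$. The error of a pair $(\cS_0,\cS_1)$ of bounded subrelations for this task is $m(E_g\setminus\cS_0\cS_1)$ or $d(f,\cS_i)$, respectively. Replacing $\cS_1$ by $\cS_1\ominus B$ only affects pairs with a coordinate in the $\cS_1$-saturation of $B$, so the resulting change of the error tends to zero with $\mu(B)$.

Enumerate the tasks so that each of them occurs infinitely often, and start from $\cS_0^0=\cS_1^0=\Delta$ and $\delta_0=1$. Using Propositions \ref{prop:product} and \ref{prop:transitive}, we inductively choose transverse bounded subrelations $\cS_0^j,\cS_1^j$, sets $B_j$ and numbers $\delta_j>0$ such that
\begin{itemize}
\item $\cS_0^j\supseteq\cS_0^{j-1}$ and $\cS_1^j\supseteq\cS_1^{j-1}\ominus B_j$, where $\mu(B_j)\leqslant2^{-j}\min_{l<j}\delta_l$;
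\item the error of $(\cS_0^j,\cS_1^j\ominus B)$ for the $j$-th task is less than $2^{-j}$ whenever $\mu(B)\leqslant\delta_j$.
\end{itemize}
Put $\cT_0^j=\cS_0^j$ and $\cT_1^j=\cS_1^j\ominus\bigcup_{l>j}B_l$. Both sequences are increasing. The pair $(\cT_0^j,\cT_1^j)$ is transverse, and its error for the $j$-th task is less than $2^{-j}$. Hence $\cR_i=\bigcup_j\cT_i^j$ are amenable subrelations with
\begin{equation}\label{eq:exact}
\cR_0\cap\cR_1=\Delta,\qquad\cR_0\cR_1=\cR .
\end{equation}

Suppose that $\cR_i$ is not doubly transitive. Then $\cR\setminus\cR_i$ is the disjoint union of two non-null sets $E_+$ and $E_-$ with $\cR_iE_\pm\cR_i=E_\pm$. Choose $f\in\mathcal F$ with $\int_{E_+}f\,dm>1$ and $\int_{E_-}f\,dm<-1$. For every $j$, both sets are unions of $(\cT_i^j,\cT_i^j)$-rectangles outside $\cT_i^j$, so $d(f,\cT_i^j)\geqslant2$. This contradicts the construction.

Double transitivity implies that $\cR_i$ is ergodic. Indeed, let $A$ be an $\cR_i$-invariant set with $0<\mu(A)<1$. Since $\cR$ is ergodic, $\cR\cap(A\times A^c)$ and $\cR\cap(A^c\times A)$ are non-null. They are disjoint subsets of $\cR\setminus\cR_i$, both invariant under multiplication by $\cR_i$ on either side, which is impossible.

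Thus $\cR_0$ and $\cR_1$ are generated by ergodic, and in particular aperiodic, transformations $U$ and $T$. The map $(m,n)\mapsto T^mU^nx$ is injective by the first equality in \eqref{eq:exact}, and its image is $\Gamma x$ by the second.
\end{proof}

\begin{Cor}\label{cor:vN}
In the situation of Theorem \ref{thm:main}, let $M=L^\infty(X)\rtimes\Gamma$, and let $u_T,u_U\in M$ be the unitaries given by $T$ and $U$.
\begin{enumerate}
\item The products $u_T^mu_U^n$, $(m,n)\in\Z^2$, form an orthonormal basis of $M$ over $L^\infty(X)$.
\item Let $N$ be generated by $L^\infty(X)$ and one of $u_T,u_U$. Then $N$ is a hyperfinite factor, and $L^2(M)\ominus L^2(N)$ is an irreducible $N$-bimodule. In particular, $N$ is a maximal proper von Neumann subalgebra of $M$.
\end{enumerate}
\end{Cor}
\begin{proof}
Identify $L^2(M)$ with $L^2(\cR)$. Item (i) says that the graphs of the maps $T^mU^n$ partition $\cR$. In (ii), $N$ is the von Neumann algebra of an ergodic amenable subrelation $\cR_i$, which is proper by \eqref{eq:exact}. The left and right actions of $L^\infty(X)$ generate $L^\infty(\cR)$. So a sub-bimodule of $L^2(\cR\setminus\cR_i)$ has the form $L^2(E)$ with $\cR_iE\cR_i=E$, and it is zero or everything by double transitivity. For an intermediate subalgebra $P$, apply this to $L^2(P)\ominus L^2(N)$.
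\end{proof}

\begin{Rem}\label{rem:cost}
The transformation $T$ generates $\cR$ together with the restriction of $U$ to any set of positive measure. So $\cR$ has cost one, as was shown for lattices in higher rank Lie groups in \cite{FMW}. Also, the conclusion of Theorem \ref{thm:main} depends only on the orbits of $T$ and $U$. By Dye's theorem \cite{Dye}, they can therefore be chosen isomorphic to any two prescribed ergodic transformations of a non-atomic standard probability space.
\end{Rem}

\subsection{Singularity}

The subgroups in \cite{AC} are singular: on a suitable compact $\Gamma$-space, every measure which they preserve is singular to all its translates by elements outside the subgroup. For a subrelation, invariant measures are replaced by equivariant fields of measures, and such fields exist whenever the subrelation is amenable. The subrelations of Theorem \ref{thm:main} are singular in this sense, and there is no need to choose the space.

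\begin{Prop}\label{prop:singular}
Let $\cS\subseteq\cR$ be doubly transitive, and let $Y$ be a compact metrizable $\Gamma$-space without an invariant probability measure. Let $(\nu_x)_{x\in X}$ be probability measures on $Y$ with $g_*\nu_x=\nu_{gx}$ for $(x,gx)\in\cS$. Then $g_*\nu_x$ and $\nu_{gx}$ are mutually singular for almost every $(x,gx)\notin\cS$.
\end{Prop}
\begin{proof}
Let $a(x,gx)=\int_Y\sqrt{d(g_*\nu_x)\,d\nu_{gx}}$ be the Hellinger affinity of the two measures. It equals one on $\cS$, and it does not change when either coordinate moves within its $\cS$-class. Hence it equals a constant $c\in[0,1]$ on $\cR\setminus\cS$. We have to show that $c=0$.

Let $\nu=\int\delta_x\otimes\nu_x\,d\mu(x)$, and let $\lambda$ be a quasi-invariant probability measure on $X\times Y$ with $\nu\ll\lambda$. In the Koopman representation on $L^2(\lambda)$, the vector $\xi=(d\nu/d\lambda)^{1/2}$ satisfies $\langle g\xi,\xi\rangle=\int a(x,gx)\,d\mu(x)\geqslant c$ for all $g$. If $c>0$, the vector $\zeta$ of minimal norm in the closed convex hull of $\Gamma\xi$ is non-zero and invariant. Then $\zeta^2\lambda$ projects to a non-zero finite invariant measure on $Y$, a contradiction.
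\end{proof}

\section{Rank one}

A map $q$ from $\Gamma$ to a unitary representation is a \emph{quasi-cocycle} if its \emph{defect} $\sup_{g,h}\|q(gh)-q(g)-gq(h)\|$ is finite. We will use two facts about an acylindrically hyperbolic group $\Gamma$.
\begin{itemize}
\item It has a maximal finite normal subgroup $Z$, and for every $n$ it has a hyperbolically embedded subgroup of the form $\mathbb F_n\times Z$ \cite[Theorem 6.14]{DGO}.
\item Every cocycle from a hyperbolically embedded subgroup to a unitary representation of $\Gamma$ extends to a quasi-cocycle on $\Gamma$ \cite[Theorem 1.4]{HO}.
\end{itemize}

\begin{Thm}\label{thm:rankone}
The orbit equivalence relation of an action of an acylindrically hyperbolic group is not a product of finitely many amenable subrelations.
\end{Thm}
\begin{proof}
Fix $k\geqslant1$ and $N>8k|Z|$. We will find $g_1,\dots,g_N\in\Gamma$ such that for all bounded subrelations $\cS_1,\dots,\cS_k$
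\begin{equation}\label{eq:rankone}
\sum_{j=1}^N\mu\big(\{x:(x,g_j^{-1}x)\in\cS_1\cdots\cS_k\}\big)\leqslant8k|Z| .
\end{equation}
This inequality passes to increasing unions, so it also holds for finite and then for amenable subrelations. Their product therefore cannot be $\cR$.

Take a hyperbolically embedded subgroup $\mathbb F\times Z$, where $\mathbb F$ is free on $a_1,\dots,a_N,b,c$. Let $\Gamma$ act on $\ell^2(\Gamma)\otimes\mathbb C^N$ by left translations, and put $\xi=|Z|^{-1/2}1_Z$. There is a cocycle $q$ on $\mathbb F$ with $q(a_j)=\xi\otimes e_j$ and $q(b)=q(c)=0$. Its values are $Z$-invariant, so it defines a cocycle on $\mathbb F\times Z$. Extend it to a quasi-cocycle $q$ on $\Gamma$, and let $D$ be the defect. Choose an integer $L\geqslant 8k^2D^2+2$ and put
\[
g_j=(a_jbcb^{-1})(a_jb^2cb^{-2})\cdots(a_jb^Lcb^{-L}).
\]
Then $q(g_j)=\sum_{l=0}^{L-1}p_l\xi\otimes e_j$, where $p_l$ is the product of the first $l$ brackets. In particular $\|q(g_j)\|^2=L$. The elements $p_1,\dots,p_{L-1}$ freely generate a free group, so convolution with $\sum_{l=0}^{L-1}\delta_{p_l}$ has norm at most $2\sqrt L$ \cite{AO}. Convolution with $\xi$ has norm $|Z|^{1/2}$. Hence
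\begin{equation}\label{eq:bessel}
\sum_{j=1}^N\sum_{s\in\Gamma}|\langle sq(g_j),\zeta\rangle|^2\leqslant4L|Z|\,\|\zeta\|^2\qquad\text{for all }\zeta\in\ell^2(\Gamma)\otimes\mathbb C^N .
\end{equation}

We now transfer $q$ to the orbits. Let $J_x\colon\ell^2(\Gamma)\otimes\mathbb C^N\to\ell^2(\Gamma x)\otimes\mathbb C^N$ be the unitary induced by $s\mapsto s^{-1}x$, and put $Q(x,g^{-1}x)=J_xq(g)$. Since $J_{g^{-1}x}=J_x\circ g$, we have
\[
\|Q(x,z)-Q(x,y)-Q(y,z)\|\leqslant D
\]
for any three points of an orbit. Let $r_i$ be a selector for $\cS_i$ and put $u_i(x)=Q(r_i(x),x)$. On each orbit, let $P$ be the orthogonal projection onto the closed span of the vectors $u_i(y)$, where $1\leqslant i\leqslant k$ and $y$ runs through the orbit.

If $(x,y)\in\cS_i$, then $Q(x,y)$ is within distance $D$ of $u_i(y)-u_i(x)$. So if $(x,y)\in\cS_1\cdots\cS_k$, then $Q(x,y)$ is within distance $2kD$ of the range of $P$. For the vectors $v_j(x)=Q(x,g_j^{-1}x)$ this gives
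\begin{equation}\label{eq:lower}
\|Pv_j(x)\|^2\geqslant L-4k^2D^2\geqslant L/2\qquad\text{whenever }(x,g_j^{-1}x)\in\cS_1\cdots\cS_k .
\end{equation}

As $\cS_i$ is bounded, $u_i$ is an element of $L^2(\cR)\otimes\mathbb C^N=\int_X^\oplus\ell^2(\Gamma x)\otimes\mathbb C^N\,d\mu(x)$. The algebra $L^\infty(X)\rtimes\Gamma$ acts on this space through the variable $x$, and the submodule generated by $u_1,\dots,u_k$ is the direct integral of the ranges of $P$. A module with $k$ generators has von Neumann dimension at most $k$, that is,
\[
\int_X\sum_{l=1}^N\|P(\delta_z\otimes e_l)\|^2\,d\mu(z)\leqslant k .
\]
By mass transport and \eqref{eq:bessel},
\[
\sum_j\int_X\|Pv_j(x)\|^2d\mu(x)=\int_X\sum_l\sum_j\sum_{x\in\Gamma z}|\langle v_j(x),P(\delta_z\otimes e_l)\rangle|^2\,d\mu(z)\leqslant4L|Z|k .
\]
Together with \eqref{eq:lower}, this proves \eqref{eq:rankone}.
\end{proof}

\begin{Thm}\label{thm:lattices}
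The three conditions of Theorem \ref{A} are equivalent.
\end{Thm}
\begin{proof}
Proposition \ref{prop:lattice} and Theorem \ref{thm:main} show that (i) implies (iii), and (iii) clearly implies (ii).

Assume that $r=1$. Then $G$ acts properly on a rank one symmetric space or on a locally finite tree, and the stabilizers of boundary points are amenable. The lattice $\Gamma$ is not amenable, so it has neither a bounded orbit nor a fixed point on the boundary. It therefore contains a loxodromic element, which satisfies the WPD condition because the action of $\Gamma$ is proper. A group with such an element is virtually cyclic or acylindrically hyperbolic \cite[Theorem 1.2]{Os}. So Theorem \ref{thm:rankone} applies, and (ii) fails.
\end{proof}

\begin{Thm}\label{thm:arithmetic}
Let $\Gamma=\mathbf G(K(S))$ be as in Theorem \ref{C}, and put $\mathbf H=\mathbf G/\Rad(\mathbf G)$. If $\Rad(\mathbf G)(K(S))$ is finite and $\sum_{v\in S}\rk_{K_v}\mathbf H=1$, then $\Gamma$ is acylindrically hyperbolic. Otherwise it has small products. In particular, Theorem \ref{C} holds.
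\end{Thm}
\begin{proof}
If $\Rad(\mathbf G)(K(S))$ is infinite, Lemma \ref{lem:permanence}(iii) applies. So we may assume that the map $\Gamma\to\mathbf H(K)$ has finite kernel.

Suppose that $S$ is finite. Then the image of $\Gamma$ is an $S$-arithmetic subgroup of $\mathbf H$, and thus a lattice in $\prod_{v\in S}\mathbf H(K_v)$ \cite[Theorems 5.7 and 5.9]{PR}. This product has positive rank, because $\Gamma$ is infinite. If the rank is at least two, we apply Proposition \ref{prop:lattice} and Lemma \ref{lem:permanence}(ii). If it is one, then $\Gamma$ acts properly on the associated symmetric space or tree, and it is acylindrically hyperbolic as in the previous proof.

Suppose that $S$ is infinite. The non-trivial semisimple group $\mathbf H$ is isotropic at all but finitely many places \cite[Theorem 6.7]{PR}. So $\mathbf G(K(S'))$ has small products for all sufficiently large finite $S'\subset S$, and Lemma \ref{lem:permanence}(i) applies.

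Theorem \ref{C} now follows from Theorems \ref{thm:main} and \ref{thm:rankone}.
\end{proof}

\section{Some examples}

\begin{Ex}
Let $\mathbf{SL}_d(\Z)$ act on the torus $\mathbb R^d/\Z^d$. For $d\geqslant3$ there are two measurable bijections $T,U$ of the torus, each given piecewise by integer matrices, such that almost every orbit is listed without repetitions by the points $T^mU^nx$. Each of them gives a hyperfinite maximal subalgebra of $L(\Z^d\rtimes\mathbf{SL}_d(\Z))$, a factor with property (T), which contains $L(\Z^d)$. For $d=2$ no finite family of transformations $T_1,\dots,T_k$ lists almost every orbit in the form $T_1^{n_1}\cdots T_k^{n_k}x$, even with repetitions.
\end{Ex}

\begin{Ex}
Let $\mathbf{SO}_3$ be the special orthogonal group of the sum of three squares. It is compact over $\mathbb R$ and has rank one over $\Q_5$ and over $\Q_{13}$. The groups $\mathbf{SO}_3(\Z[1/5])$ and $\mathbf{SO}_3(\Z[1/65])$ act essentially freely and ergodically on the round sphere, and neither of them is boundedly generated \cite{CRRZ}. The orbit equivalence relation of the first group is not a finite product of amenable subrelations. That of the second is a product of two transverse, doubly transitive, amenable subrelations.
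\end{Ex}

Theorem \ref{thm:main} also applies to groups which are not linear. The product set estimate in our last example is due to Slutsky \cite{Sl}.

\begin{Ex}
Let $\Gamma=\Gamma_1\times\Gamma_2$ be a product of two infinite finitely generated groups. Any finite $\Sigma\subset\Gamma$ lies in a product $\Sigma_1\times\Sigma_2$ of finite symmetric generating sets containing $1$. For $g\in\Gamma_i$ of word length $n$, put $\ell_i(g)=\log|\Sigma_i^n|$. This function is symmetric and subadditive, and $|\{\ell_i\leqslant t\}|\asymp e^t$. The sets $F_t=\{(g_1,g_2):\ell_1(g_1)+\ell_2(g_2)\leqslant t\}$ therefore satisfy $|F_t|\asymp te^t$ and $F_t\Sigma F_t^{-1}\subseteq F_{2t+c}$, so $\Gamma$ has small products. Thus the orbits of every action of $\Gamma$ are parametrized bijectively by $T^mU^n$, even if $\Gamma_1$ and $\Gamma_2$ have no infinite amenable subgroups. This strengthens the fixed price one theorem of Khezeli \cite{Kh} for these groups.
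\end{Ex}

\end{document}
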